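# On the integrable Frenkel–Kontorova potentials of small amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the twist maps $x_{j+1}-2x_j+x_{j-1}=V'(x_j)$ with a small periodic potential. Suppose that every rational rotation number in some interval, however short and wherever placed, carries an invariant circle of periodic points. We show that $V$ is then one of the integrable potentials found by Suris, possibly with a reduced period. The result follows from a characterization of the equations satisfied by the top harmonics. We also describe the local shape of the set of integrable potentials. It has crossings, and it has infinitesimal deformations that are obstructed only at second order.

*Keywords:* Frenkel–Kontorova model, standard-like maps, Suris potential, resonances, rigidity

*Mathematics Subject Classification:* Primary: 37E40; Secondary: 37J40, 37J70

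## 1. Introduction

We consider the Frenkel–Kontorova equation
$$x_{j+1}-2x_j+x_{j-1}=V'(x_j),\qquad j\in\mathbb Z,\tag{1.1}$$
where $V$ is real, $2\pi$-periodic and of zero mean. It defines an area-preserving twist map $T:(x_{j-1},x_j)\mapsto(x_j,x_{j+1})$, which is the standard map when $V$ is a cosine.

A rational number $\rho=r/q$, in lowest terms, is a *closed resonance* if it carries an invariant circle of periodic points. This means that some increasing homeomorphism $h$ of $\mathbb R$, commuting with translation by $2\pi$, satisfies
$$h+h^{-1}-2\,\mathrm{id}=V',\qquad h^q=\mathrm{id}+2\pi r .$$
We call $V$ *$J$-integrable* if every rational number in the interval $J$ is closed.

The known examples are due to Suris [Su]. A *Suris potential of order $\ell$* is given by
$$V'(x)=-\frac2\ell\,\arg\big(1+Ae^{i\ell x}+Be^{2i\ell x}\big),\qquad A,B\in\mathbb C,\quad |A|+|B|<1 .\tag{1.2}$$
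The corresponding map has the first integral
$$2\cos\ell(x'-x)+2\,\mathrm{Re}\big[A(e^{i\ell x}+e^{i\ell x'})+Be^{i\ell(x+x')}\big].\tag{1.3}$$
We address two problems.

- (I) Are these the only small potentials that are integrable on some interval?
- (II) What is the local shape of the set of integrable potentials, and do the first-order resonance conditions detect it?

Problem (I) is the analogue for (1.1) of the local Birkhoff conjecture for billiards. That conjecture was proved in [ADK, KS] using caustics of all rotation numbers $1/q$, $q\ge3$. Caustics near the boundary were treated in [HKS, Ko], for most noncircular ellipses; see [Hu] for interior caustics and [OA] for a recent global result. For (1.1), Suris classified the maps having an integral of a prescribed form. Fierobe and Tsodikovich [FT] adapted the linear method of [ADK] and proved local rigidity of the Suris family. To our knowledge this is the strongest result on (I); it concerns the order $\ell=1$ and a prescribed wide band of rotation numbers.

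We solve (I) for every interval.

**Theorem 1.1.** *For every open interval $J\subset(0,1)$ there are $m\in\mathbb N$ and $\varepsilon>0$ with the following property. Every $J$-integrable potential with $\|V\|_{C^m}<\varepsilon$ is a Suris potential, of some order $\ell\le 2/|J|$.*

In particular, if $V$ has least period $2\pi$, then $\ell=1$. Higher orders do occur on short intervals. The first-order conditions alone do not suffice to prove the theorem (Section 5). Our constants $m,\varepsilon$ are not effective, and we prove nothing about large potentials.

The starting point is an idea that Marchionna and Panizzi [MP], following Levy and Keller [LK], used for Hill equations. If the $k$-th harmonic of a coefficient has size $\epsilon^k$, disturbances travel at finite speed in the plane of frequency and order. The $k$-th resonance is then first felt at order $\epsilon^k$, and only through the top harmonics. Conversely, the vanishing of these leading terms determines the harmonics one after another. A similar degree count for billiards appears in [KR].

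For (1.1), write $iV'=\sum_{k\neq0}f_ke^{ikx}$, put $X_j=e^{ix_j}$, and keep only $k>0$. This gives the *top-harmonic equation*
$$X_{j+1}X_{j-1}=X_j^2\,e^{f(X_j)},\qquad f(X)=\sum_{k\ge1}f_kX^k,\tag{1.4}$$
which generalizes the semi-standard map of [GP]. A root of unity $\lambda$ of order $q$ is *closed* if (1.4) has a $q$-periodic formal solution $X_j=\lambda^jX+O(X^2)$ with $X_0=X$.

**Theorem 1.2.** *For $f\in X\mathbb C[[X]]$ the following are equivalent:*

1. *all roots of unity in some open arc are closed;*
2. *all but finitely many roots of unity are closed;*
3. *$e^{-\ell f}=1+AX^\ell+BX^{2\ell}$ for some $\ell\ge1$ and $A,B\in\mathbb C$.*

The passage from 1 to 2 uses Galois conjugation, which Koval [Ko] brought into the linearized billiard problem. Our treatment of high harmonics borrows the deformed Fourier basis of [ADK].

Section 2 proves Theorem 1.2, and Section 3 proves Theorem 1.1. Section 4 solves problem (II) for the top-harmonic equation and supplies an inequality used in Section 3. Section 5 gives an application and examples. Appendix A contains the arithmetic argument.

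## 2. The top-harmonic equation

We allow the $f_k$ to lie in a finite-dimensional commutative local $\mathbb C$-algebra $\mathcal K$, with maximal ideal $\mathfrak m$. Nilpotent coefficients will be needed in Section 4.

Let $\lambda$ have order $q$, and put $X_j=\lambda^jXe^{y_j}$ with $y_j\in X\mathcal K[[X]]$. The problem
$$y_{j+1}-2y_j+y_{j-1}=f(X_j)\quad(0<j<q),\qquad y_0=y_q=0,\tag{2.1}$$
has a unique solution, found order by order. Define $R_{\lambda,k}$ by
$$\frac1q\sum_{j=0}^{q-1}f(X_j)=\sum_{k\ge1}R_{\lambda,k}(f)X^k .\tag{2.2}$$
Summing (2.1), we see that $\lambda$ is closed exactly when all $R_{\lambda,k}(f)$ vanish.

Give $f_k$ the weight $k$. By induction, $R_{\lambda,k}$ is a homogeneous polynomial of weight $k$ with coefficients in $\mathbb Q(\lambda)$. A Galois automorphism sending $\lambda$ to $\lambda'$ sends $R_{\lambda,k}$ to $R_{\lambda',k}$. Moreover
$$R_{\lambda,k}=f_k+(\text{a polynomial in }f_1,\dots,f_{k-1})\qquad\text{if }\lambda^k=1 .\tag{2.3}$$

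In the variables $u=1/X_j$, $v=1/X_{j+1}$, the map is $T=\sigma\circ\tau$, where
$$\tau(u,v)=(v,u),\qquad \sigma(u,v)=\big(u,\phi(u)/v\big),\qquad \phi(u)=u^2e^{-f(1/u)} .$$

### 2.1. Proof of Theorem 1.2: direct problem

We prove that 3 implies 2; clearly 2 implies 1. For $\ell=1$ we have $\phi=u^2+Au+B$, and both involutions preserve
$$\Pi=\frac{u^2+v^2+A(u+v)+B}{uv}=\frac Au+\frac vu+\frac{\phi(u)}{uv}.\tag{2.4}$$
On the level set $\Pi=K$, the sequence $u_j=1/X_j$ satisfies
$$u_{j+1}+u_{j-1}=Ku_j-A .\tag{2.5}$$
Let $K=\lambda+\lambda^{-1}$ with $\lambda\ne\pm1$. The level set contains a formal curve $u/v=\lambda+O(X)$, and every solution of (2.5) has period $q$. Thus $\lambda$ is closed. For general $\ell$, the same argument applied to $X_j^\ell$ shows that $\lambda$ is closed whenever $\lambda^{2\ell}\neq1$.

### 2.2. Existence of finitely many open resonances

Fix an open interval $J\subset(0,1)$. Let $\mathfrak j\subset\mathbb C[f_1,f_2,\dots]$ be generated by the $R_{\lambda,k}$ with $\lambda\in e^{2\pi iJ}$. Let $\mathfrak j_{<k}$ be generated by those of weight less than $k$.

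**Lemma 2.1.** *For every large $M$ there is a finite family $\mathbf R$ of these generators, of weights at most $M$, with the following properties.*

*(a) Every zero of $\mathbf R$ in $\mathcal K^M$ extends uniquely to a zero of $\mathfrak j$.*

*(b) For $k>M$, all $R_{\lambda,k}$ with $\lambda\in e^{2\pi iJ}$ and $\lambda^k=1$ are congruent modulo $\mathfrak j_{<k}$. Any one of them, together with $\mathfrak j_{<k}$, generates $\mathfrak j_{<k+1}$.*

*Proof.* For each $k>1/|J|$ choose $\lambda_k\in e^{2\pi iJ}$ with $\lambda_k^k=1$. By (2.3), the equations $R_{\lambda_k,k}=0$ eliminate all $f_k$ with $k>1/|J|$. The remaining polynomial ring is Noetherian. Hence $\mathfrak j$ is generated by a finite family $\mathbf R$ of weights at most $M$ and by the $R_{\lambda_k,k}$ with $k>M$. This proves (a).

For (b), we have $R_{\lambda,k}\equiv cR_{\lambda_k,k}$ modulo $\mathfrak j_{<k}$ for a constant $c$. Comparing the coefficients of $f_k$ gives $c=1$. ∎

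**Lemma 2.2.** *For all but finitely many roots of unity $\lambda$, every $R_{\lambda,k}$ belongs to $\mathfrak j$.*

The proof is in Appendix A. In particular, 1 implies 2 in Theorem 1.2.

### 2.3. Proof of Theorem 1.2: inverse problem

**Lemma 2.3.** *Suppose that all but finitely many roots of unity are closed for $f\in X\mathcal K[[X]]$. For every sufficiently divisible $n$ there is a first integral*
$$P=\frac{N(u,v)}{(uv)^n}=\sum_{|j|\le n}P_j(u)v^j,$$
*where $N$ is a symmetric polynomial of degree $2n$ with top part $u^{2n}+v^{2n}$. It satisfies*
$$P_{-j}=\phi^jP_j,\qquad\text{and in particular}\quad N(u,0)=\phi(u)^n.\tag{2.6}$$

*Proof.* **Step 1: a formal integral.** Put $X=1/u$ and $Y=u/v$, so that $T(X,Y)=(XY,Ye^{f(XY)})$. Invariance of $I=\log Y+\sum_{k\ge1}X^kI_k(Y)$ is equivalent to
$$(1-Y^k)I_k=Y^k\Big(f_k+\sum_{j<k}D_{jk}I_j\Big),$$
where each $D_{jk}$ is a polynomial in $Y\partial_Y$ with coefficients in $\mathcal K$. By induction, $I_k$ is rational, has poles only at roots of unity, is bounded at infinity, and is $O(Y^k)$ at zero.

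The same computation gives a uniqueness property: *an invariant series in $X$, with coefficients rational in $Y$, is zero if it vanishes at $X=0$.* Since $\tau$ conjugates $T$ to $T^{-1}$, it follows that $I\circ\tau=-I$.

**Step 2: behaviour at a resonance.** Let $\lambda$ have order $q$. Put $t=\log(Y/\lambda)$, $\mathcal O=\mathcal K[[t,X]]$ and $\mathcal M=\mathcal K((t))[[X]]$. We use the classical formal interpolation of a map by a flow.

Pullback by $T^q$ is an automorphism $F$ of both rings, with $Ft=t+O(X)$ and $FX=Xe^{qt}+O(X^2)$. If $t$ has weight 1 and $X$ has weight 2, then $F-1$ raises weights. Hence $\mathcal D=\log F$ converges on both rings and is a derivation,
$$\mathcal D=b\,X\partial_X+Xa\,\partial_t,\qquad a,b\in\mathcal O,\quad b(0,t)=qt .$$
The maps $e^{j\mathcal D}=F^j$ preserve $dX\wedge dt/X$, and their Taylor coefficients are polynomial in $j$. Differentiating at $j=0$ gives $b_X+a_t=0$. So there is $H\in\mathcal O$ with $H_t=b$, $H_X=-a$ and $H(0,t)=qt^2/2$.

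Both $H$ and $I-\log\lambda$ are annihilated by $\mathcal D$. Since $\mathcal D(X^kh(t))=kqtX^kh+O(X^{k+1})$, an element of $\mathcal M$ annihilated by $\mathcal D$ is determined by its value at $X=0$. Therefore
$$(I-\log\lambda)^2=2H/q\in\mathcal O.\tag{2.7}$$

Suppose now that $\lambda$ is closed. Then $T^q$ fixes the curve $t=y_1(X)$ pointwise, so $a$ and $b$ vanish on it. Thus $2H/q=(t-y_1)^2U$ with $U\in\mathcal O$ and $U(0,t)=1$. It follows that $I-\log\lambda=(t-y_1)\sqrt U\in\mathcal O$.

**Step 3: the polynomial.** Choose $n$ so that $\lambda^{2n}=1$ for every $\lambda$ that is not closed, and set $P=e^{nI}+e^{-nI}$. If $\lambda^{2n}=1$, then $P=\pm2\cosh n(I-\log\lambda)$ is regular at $\lambda$ by (2.7). At the other roots of unity, $I$ itself is regular.

The coefficient of $X^k$ in $P$ is therefore a Laurent polynomial in $Y$. By Step 1, its exponents lie in $[k-n,n]$. Since $X^kY^j=u^{j-k}v^{-j}$, this gives the stated form of $P$. Finally, $P$ is invariant under $\tau$ and $T$, hence under $\sigma$, which is (2.6). ∎

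**Lemma 2.4.** *In the situation of Lemma 2.3, let $\phi_0$ be the reduction of $\phi$ modulo $\mathfrak m$. Let $\ell$ be the least positive integer for which $\phi_0^\ell$ is rational. Then $\ell$ divides $n$, the integral $P$ depends only on $u^\ell,v^\ell$, the series $f$ depends only on $X^\ell$, and*
$$\phi_0^\ell=u^{2\ell}+Au^\ell+B .$$

*Proof.* By (2.6), $\phi_0^n$ is a polynomial, so $\ell$ exists and divides $n$.

Let $\ell\nmid j$, and suppose that the coefficients of $P_j$ lie in $\mathfrak m^i$. Modulo $\mathfrak m^{i+1}$ we have $P_{-j}=\phi_0^jP_j$. Since $\phi_0^j$ is not rational, those coefficients lie in $\mathfrak m^{i+1}$. By induction $P_j=0$.

By symmetry, $P$ depends only on $u^\ell,v^\ell$. Then (2.6) shows that $f$ depends only on $X^\ell$. Finally, $\phi_0^\ell$ is a rational function of $u^\ell$ and one of its powers is a polynomial. It is therefore a polynomial, and it is monic of degree $2\ell$ in $u$. ∎

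Taking $\mathcal K=\mathbb C$ proves that 2 implies 3, and completes the proof of Theorem 1.2. We call the integer $\ell$ in Lemma 2.4 the *minimal order*.

## 3. Proof of Theorem 1.1

For a convergent series $b=\sum_{k\ge1}b_kX^k$ and small $\epsilon>0$, put
$$U_\epsilon[b](x)=-\sum_{k\ge1}\frac{\epsilon^k}{k}\big(b_ke^{ikx}+\bar b_ke^{-ikx}\big).$$
This is the real potential with $f_k=\epsilon^kb_k$ for $k>0$. If $b$ has the form 3 of Theorem 1.2, then $U_\epsilon[b]$ is exactly a Suris potential. In what follows, "holomorphic in the parameters" means holomorphic after complexifying their real and imaginary parts.

### 3.1. Expansion of the minimal action

For $\rho=r/q$ define
$$L_\rho(x;V)=\frac1q\min\Big\{\sum_{j=0}^{q-1}\big[\tfrac12(x_{j+1}-x_j)^2+V(x_j)\big]:\ x_0=x,\ x_q=x+2\pi r\Big\}.$$
Clearly
$$|L_\rho(x;V)-L_\rho(x;\tilde V)|\le\|V-\tilde V\|_\infty .\tag{3.1}$$

Suppose that $h$ is an increasing homeomorphism with $h+h^{-1}-2\,\mathrm{id}=V'$, and let $S'=\mathrm{id}-h^{-1}$. Comparing gradients gives the classical calibration identity
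$$\tfrac12(x'-x)^2+V(x)+S(x)-S(x')=\text{const}+\int_{h(x)}^{x'}\big(h^{-1}(s)-x\big)\,ds .\tag{3.2}$$
The integral is nonnegative and vanishes only for $x'=h(x)$. Summing (3.2) proves the following.

**Lemma 3.1.** *If $\rho$ is closed, the orbits of $h$ are the minimizers, and $L_\rho(\cdot;V)$ is constant.*

The next lemma is the finite-propagation property in our setting. Hats denote Fourier coefficients.

**Lemma 3.2.** *Let $b$ be holomorphic in $X$ near $0$ and in finitely many parameters. Fix $\rho$ and $k\ge1$, and put $\lambda=e^{2\pi i\rho}$. Then*
$$-k\,\epsilon^{-k}\hat L_\rho(k;U_\epsilon[b])=R_{\lambda,k}(b)+O(\epsilon^2),$$
*locally uniformly in the parameters, together with all parameter derivatives.*

*Proof.* For small $\epsilon$ the action is strictly convex in $x_1,\dots,x_{q-1}$. The equations for $x_j-x-2\pi\rho j$ involve $\epsilon$ and $x$ only through $Z_\pm=\epsilon e^{\pm ix}$. By the implicit function theorem, $L_\rho$ is holomorphic in $Z_+,Z_-$ and the parameters. Its $k$-th Fourier coefficient collects the monomials $Z_+^{k+i}Z_-^i$, $i\ge0$. For $Z_-=0$ the equations become (2.1), and $i\partial_xL_\rho=\frac iq\sum V'(x_j)$ becomes (2.2). ∎

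### 3.2. Local models

Choose an open interval $J_0\subset J$ whose closure avoids $\frac1{12\ell}\mathbb Z$ for all $\ell\le1/|J|$. Apply Lemma 2.1 to $J_0$, with $M\ge4/|J_0|$, and let $\mathbf R$ be the resulting family. Set
$$\vartheta=\frac1{2M+2},\qquad m=10(M+1)^2+2,\qquad \varsigma=(1-\vartheta)\log\frac1\epsilon .$$

Let $b^*\ne0$ be a series of the form 3, with minimal order $\ell\le1/|J|$ and parameters $A^*,B^*$. Put $W=X^\ell$. We define a family $G(z)$ with $G(z^*)=b^*$. Here $z=(A,B)$ in the first case, and $z=(A,B,E)$ with $E^*=0$ in the other two.

| Case | Model | $(\nu,\kappa)$ |
|---|---|---|
| (R) $A^*B^*\ne0$ | $e^{-\ell G}=1+AW+BW^2$ | $\nu=0$ |
| (X) $A^*=0$ | $e^{-2\ell G}=(1+AW+BW^2)^2+EW^4$ | $(E,A)$ or $(A,E)$ |
| (N) $B^*=0$ | $e^{-\ell G}=1+AW+BW^2+\dfrac{EW^3}{1+AW}$ | $(E,B)$ |

Every $b\in\mathbb C^M$ near the truncation of $b^*$ is uniquely the truncation of $G(z)+w$, with $(z,w)$ near $(z^*,0)$, if we normalize the polynomial $w$ as follows. It has degree at most $M$, and $w_\ell=w_{2\ell}=0$. In addition $w_{4\ell}=0$ in case (X), and $w_{3\ell}=0$ in case (N). Indeed, the corresponding coefficients of $G$ depend triangularly on $z$.

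We also use the trivial model (O), in which $G=0$, $\nu=0$, and $w$ ranges over a bounded subset of $\mathbb C^M$. In all cases put
$$\eta=|w|+|\nu|\,(|\nu|+|\kappa|).$$

**Lemma 3.3.** *Let $\nu=0$ and $g=U_\epsilon[G(z)]$, with $\epsilon$ small.*

*(a) There are maps $\Xi_\rho(\theta)=\theta+O(\epsilon^\vartheta)$, with periodic remainder, such that $\Xi_\rho(\theta+2\pi\rho j)$ solves (1.1) for $g$ when $\rho\in J_0$. They are real for real data. They are holomorphic for $|\mathrm{Im}\,\theta|<\varsigma+1$, in the parameters, and in $\rho$ on a fixed neighbourhood of $\overline{J_0}$. In particular, $g$ is $J_0$-integrable.*

*(b) If also $\kappa=0$, then for rational $\rho\in J_0$ the first derivatives of $L_\rho(x;U_\epsilon[G(z)])$ in $\mathrm{Re}\,\nu$ and $\mathrm{Im}\,\nu$ do not depend on $x$.*

*Proof.* (a) The potential $g$ is a Suris potential of order $\ell'=\ell$ or $2\ell$. Let $P$ be its integral (1.3). For $|\mathrm{Im}\,x|<\varsigma+3$ and bounded $x'-x$,
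$$P=2\cos\ell'(x'-x)+O(\epsilon^\vartheta).$$
Since $\sin2\pi\ell'\rho\neq0$ on $\overline{J_0}$, the level sets near $x'-x=2\pi\rho$ are invariant graphs $x'=x+y+O(\epsilon^\vartheta)$, with $y$ constant. By area preservation, the map on each graph preserves $dx/\partial_{x'}P$. The normalized primitive of this form is an angle $\theta=x+O(\epsilon^\vartheta)$ in which the map is a rotation by $y+O(\epsilon^\vartheta)$. Inverting these two relations gives $\Xi_\rho$.

(b) The derivative of $L_\rho$ in a direction $\dot V$ is the average $\langle\dot V\rangle$ over the periodic orbit through $x$. It is constant in $x$ if $\dot V$ is tangent to a family covered by (a). This settles case (X), where both $A=0$ and $E=0$ are Suris families.

In case (N), rescale $x$ so that $\ell=1$, and let $A$ now denote the small parameter of $g$. The tangent directions in $A$ and $B$ show that $\langle\log(1+AX)\rangle$ and $\langle X\rangle$ are constant. The variation in $E$ is the real part of a linear combination of $1$, $X$, $\log(1+AX)$ and $1/(1+AX)$.

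Regard (1.3) as a quadratic equation for $e^{ix'}$. Adding its two roots gives
$$X_{j+1}+X_j+X_{j-1}=\frac{P+1}{A}-\frac{P+1+|A|^2}{A\,(1+AX_j)} .\tag{3.3}$$
The constant $P+1+|A|^2$ is nonzero, because $\overline{J_0}$ avoids $\frac1{3\ell}\mathbb Z$. Averaging (3.3) shows that $\langle1/(1+AX)\rangle$ is constant too. ∎

Call a function $\Phi(z,w)$ *adapted* if it vanishes for $\nu=w=0$, and its first derivatives in $\nu$ vanish for $\nu=w=\kappa=0$. On a product of balls, Taylor's formula gives
$$|\Phi|\lesssim\|\Phi\|_{C^2}\,\eta .\tag{3.4}$$
By Lemma 3.3, the nonconstant Fourier coefficients of $L_\rho(\cdot;U_\epsilon[G(z)+w])$ are adapted for $\rho\in J_0$. By Lemma 3.2, so are the corresponding $R_{\lambda,k}(G(z)+w)$. The reverse inequality is proved in Section 4.

**Proposition 3.4.** *Near $(z^*,0)$,*
$$|\mathbf R(G(z)+w)|\gtrsim\begin{cases}|w|&\text{in case (R)},\\ |w|+|AE|&\text{in case (X)},\\ |w|+|BE|+|E|^2&\text{in case (N)}.\end{cases}$$
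*Thus $|\mathbf R|\gtrsim\eta$, provided that in case (X) we choose $(\nu,\kappa)$ with $|\nu|\le|\kappa|$.*

### 3.3. The high harmonics

**Proposition 3.5.** *Consider a sequence of $J_0$-integrable potentials $V\to0$ in $C^m$. Write*
$$V=V^\flat+V^\sharp,\qquad V^\flat=U_\epsilon[G(z)+w],$$
*where $\epsilon\to0$ and $V^\sharp$ has no harmonics $|k|\le M$. Assume that the model is (O), or that $(z,w)\to(z^*,0)$. Then eventually*
$$\|V^\sharp\|_{C^1}\lesssim\epsilon^{M+1/2}\,\eta .$$

*Proof.* Let $g$ be obtained from $V^\flat$ by setting $\nu=w=0$, and put
$$D=\epsilon^\vartheta(|\nu|+|w|)+\|V^\sharp\|_{C^1},\qquad Q=D^{-1/5}.$$
We may assume $D>0$; note that $D\to0$. Let $\rho_*$ be the midpoint of $J_0$. For $k>M$ put $\rho_k=\lfloor k\rho_*\rfloor/k\in J_0$; its denominator $q$ divides $k$. Define
$$\mu_k=\widehat{V^\sharp\circ\Xi_{\rho_k}}(k),\qquad \Phi_k=\frac1{2\pi}\int_0^{2\pi}L_{\rho_k}\big(\Xi_{\rho_k}(\theta);V^\flat\big)e^{-ik\theta}\,d\theta .$$

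**Step 1: comparison of minimizers.** Let $x_j^0=\Xi_{\rho_k}(\theta+2\pi\rho_kj)$. Consider a configuration with the same endpoints, and put $d=\max|x_j-x^0_j|$.

For $g$, the integral in (3.2) is at least $\frac14(x'-h(x))^2$, and $h$ is a rotation in the coordinate $\theta$. By the Cauchy–Schwarz inequality, the total $g$-action therefore exceeds its minimum by at least $cd^2/q$. Replacing $g$ by $\tilde V$ changes this excess by at most $qd\|\tilde V-g\|_{C^1}$. Every minimizer for $\tilde V$ thus satisfies
$$d\lesssim q^2\|\tilde V-g\|_{C^1}.\tag{3.5}$$

The difference $L_{\rho_k}(V)-L_{\rho_k}(V^\flat)$ lies between the averages of $V^\sharp$ over the two minimizers. Also, $L_{\rho_k}(V)$ is constant. Taking the $k$-th Fourier coefficient in $\theta$ and using (3.5), we get
$$|\mu_k+\Phi_k|\lesssim k^2D\,\|V^\sharp\|_{C^1}.\tag{3.6}$$

**Step 2: the size of $\Phi_k$.** Allow complex parameters and $|\mathrm{Im}\,\theta|\le\varsigma$. A critical configuration $x_j^0+y_j$ for $V^\flat$, with $y_0=y_q=0$, solves
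$$y_{j+1}-\big(2+g''(x_j^0)\big)y_j+y_{j-1}=(V^\flat)'(x_j^0+y_j)-g'(x_j^0)-g''(x_j^0)y_j .$$
The left side annihilates $\xi_j=\Xi_{\rho_k}'(\theta+2\pi\rho_kj)=1+o(1)$. With $y_j=\xi_j\zeta_j$, its product with $\xi_j$ equals
$$\xi_j\xi_{j+1}(\zeta_{j+1}-\zeta_j)-\xi_{j-1}\xi_j(\zeta_j-\zeta_{j-1}).$$
Two summations therefore invert it, with norm $O(q^2)$ in $\ell^\infty$.

On the strip, $V^\flat-g=O(\epsilon^\vartheta(|\nu|+|w|))$. For suitable small constants $c_1,c_2$, the equation is thus a contraction on $|y|\le c_1q^{-2}$ whenever
$$|\nu|+|w|\le\varrho:=\min\big(\varrho_0,\ c_2k^{-4}\epsilon^{-\vartheta}\big).$$
Here $\varrho_0$ is a fixed radius on which the model is defined; in case (O) we take it larger than $2\sup|w|$. For real data, (3.5) shows that the fixed point is the minimizer.

The critical value is bounded and holomorphic. Shifting the contour gives $|\Phi_k|\lesssim e^{-k\varsigma}$ on this parameter domain. The function $\Phi_k$ is adapted, by Lemma 3.3. For $k\le Q$, the actual parameters eventually satisfy $|\nu|+|w|\le\varrho/2$. Cauchy's estimates and (3.4) now give
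$$|\Phi_k|\lesssim k^8\epsilon^{(1-\vartheta)k}\,\eta\qquad(M<k\le Q).\tag{3.7}$$

**Step 3: recovering $V^\sharp$.** Put $F=V^\sharp\circ\Xi_{\rho_*}$. Since $|\rho_k-\rho_*|\le1/k$, we have $\Xi_{\rho_k}^{-1}\circ\Xi_{\rho_*}=\mathrm{id}+o(1)/k$ on a fixed strip, uniformly in $k$. Changing variables gives
$$\mu_k=\hat F(k)+\sum_j\omega_{k,j}\hat F(k-j),\qquad |\omega_{k,j}|\le o(1)\,e^{-|j|}.$$
For $|k|\le M$ we have $\hat F(k)=o(1)\|V^\sharp\|_{C^1}$, because $V^\sharp$ has no such harmonics. Summing, using that $F$ is real, and absorbing the small terms, we obtain
$$\|V^\sharp\|_{C^1}\lesssim\sum_k(1+|k|)\,|\hat F(k)|\lesssim\sum_{k>M}k|\mu_k| .$$

**Step 4: summation.** For $k\le Q$ use (3.6) and (3.7). For $k>Q$ use $|\mu_k|\lesssim k^{-m}$, which follows from the $C^m$ bound. This gives
$$\|V^\sharp\|_{C^1}\lesssim\epsilon^{M+1/2}\eta+D^{1/5}\|V^\sharp\|_{C^1}+D^{(m-2)/5}.$$
Since $(|\nu|+|w|)^2\lesssim\eta$ and $\vartheta(m-2)/5=M+1$, the last term is $O(\epsilon^{M+1}\eta)+o(\|V^\sharp\|_{C^1})$. The assertion follows. ∎

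### 3.4. Conclusion of the proof of Theorem 1.1

Suppose that there is a sequence of $J$-integrable potentials $V\to0$ in $C^m$, none of which has the asserted form. We pass to subsequences freely.

If $f_1=\dots=f_M=0$ along the sequence, apply Proposition 3.5 in case (O), with $w=0$. It gives $V=0$, which is excluded. We may therefore put
$$\epsilon=\max_{1\le k\le M}|f_k|^{1/k}>0,\qquad b_k=\epsilon^{-k}f_k\quad(k\le M),$$
and assume $b\to b^*\neq0$.

In case (O), Proposition 3.5 gives $\|V^\sharp\|_{C^1}\lesssim\epsilon^{M+1/2}$. By (3.1) and Lemmas 3.1 and 3.2,
$$R_{\lambda,k}(b^*)=0\qquad\text{for all }\lambda\in e^{2\pi iJ},\ k\le M .$$
By Lemma 2.1 and Theorem 1.2, $b^*$ extends to a series of the form 3. By (2.3), its first nonzero coefficient has index at most $1/|J|$. Hence its minimal order satisfies $\ell\le1/|J|$.

Now write $b$ as the truncation of $G(z)+w$, using the model attached to $b^*$. In case (X), choose $(\nu,\kappa)$ so that $|\nu|\le|\kappa|$ along the sequence. Let $R_{\lambda,k}$ be a component of $\mathbf R$, with $\lambda=e^{2\pi i\rho}$.

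The error term in Lemma 3.2 is adapted, so it is $O(\epsilon^2\eta)$ by (3.4). By (3.1), Lemma 3.1 and Proposition 3.5,
$$\epsilon^{-k}|\hat L_\rho(k;V^\flat)|\le\epsilon^{-k}\|V^\sharp\|_\infty\lesssim\epsilon^{1/2}\eta .$$
Thus $|\mathbf R(b)|\lesssim\epsilon^{1/2}\eta$. Proposition 3.4 forces $\eta=0$ eventually, and then $V^\sharp=0$. So $V=U_\epsilon[G(z)]$ with $\nu=0$. This is a Suris potential of order $\ell$ or $2\ell$, a contradiction. ∎

## 4. Shape of the set of integrable potentials

We prove Proposition 3.4 by studying solutions with nilpotent coefficients.

Take a zero of $\mathbf R$ over $\mathcal K$ that reduces to $b^*$. By Lemmas 2.1–2.3, it extends to a series with a polynomial integral. By Lemma 2.4, we may replace $u^\ell,v^\ell,\phi^\ell,n/\ell$ by $u,v,\phi,n$. We may also assume that the new $n$ is divisible by 6. Then
$$\phi_0=u^2+Au+B,\qquad (A,B)=(A^*,B^*)\ne(0,0).$$

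Let $\mathcal T$ be the polynomial with $\mathcal T(x+x^{-1})=x^n+x^{-n}$. By the uniqueness in Lemma 2.3, $P=\mathcal T(\Pi)$ whenever $\phi$ is a quadratic polynomial, over any $\mathcal K$. In that case (2.4) gives
$$P_1=\frac{\mathcal T'(A/u)}{u}+\frac{\mathcal T'''(A/u)}{2u^3}\,\phi+O(\phi^2),\qquad P_2=\frac{\mathcal T''(A/u)}{2u^2}+O(\phi).\tag{4.1}$$
The polynomial $\mathcal T'$ has $n-1$ simple zeros in $(-2,2)$, among them $0$ and $-1$. We write $P^0$ for the reduction of $P$ modulo $\mathfrak m$.

**Lemma 4.1.** *Let $\mathcal K=\mathbb C[s]/(s^2)$ and $\phi=\phi_0+s\dot\phi$. Then $\dot\phi$ is a linear combination of $1$ and $u$, together with $1/\phi_0$ in case (X) and $1/(u+A)$ in case (N). In other words, it is tangent to the model $G$.*

*Proof.* Write $P=P^0+s\dot P$ and $\dot P=\dot N/(uv)^n$, so that $\deg\dot N<2n$. From (2.6),
$$\dot N(u,0)=n\phi_0^{n-1}\dot\phi,\qquad \dot P\circ\sigma-\dot P=\frac{\dot\phi}{\phi_0}\,\mathcal T'(\Pi)\,v\,\partial_v\Pi ,\tag{4.2}$$
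where $\sigma$ and $\Pi$ refer to $\phi_0$. In particular $\dot\phi$ is rational.

Let $\mathcal T'(K)=0$, and let $\Gamma_K$ be the conic $Q_K:=uv(\Pi-K)=0$. It is reduced, and its points at infinity lie off the axes. By (4.2), the restriction of $\dot P$ to $\Gamma_K$ is invariant under $T$, which acts there by the affine recurrence (2.5). This restriction vanishes at infinity, and its poles lie on $uv=0$. So either it vanishes identically, or there is an orbit on $\Gamma_K$ with $u_ju_{j+1}=0$ for all $j$.

Such an orbit is not identically zero, because $(A,B)\ne(0,0)$. Suppose $u_1\ne0$. Then $u_0=u_2=0$ and $Ku_1=A$.

- If $K=0$, then $A=0$.
- If $K\ne0$, then $A\neq0$, and $u_3=-A-A/K$ equals either $0$ or $A/K$. The second value gives $K=-2$, which is excluded. The first gives $K=-1$ and $B=\phi_0(0)=u_1u_3=0$.

Thus $Q_K$ divides $\dot N$ for every zero $K$ of $\mathcal T'$, except possibly $K=0$ in case (X) and $K=-1$ in case (N). The $Q_K$ are pairwise coprime, and $Q_K(u,0)=\phi_0$. By (4.2), $\dot\phi$ is a polynomial in case (R), and $\phi_0\dot\phi$ is a polynomial in the other cases. Since $\dot\phi=O(u)$ at infinity, case (R) is settled.

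For the remaining cases we use (2.6) with $j=1$:
$$\dot P_{-1}=\phi_0\dot P_1+P_1^0\dot\phi .\tag{4.3}$$

In case (N), (4.3) shows that $u^nP_1^0\dot\phi$ is a polynomial. At $u=0$, the factor $u^nP_1^0$ equals the coefficient of $v^{n+1}$ in $\phi_0(v)^n$, which is $nA^{n-1}\neq0$. So $\dot\phi$ has no pole at $0$.

In case (X), we have $P_1^0=0$ and $\dot\phi=c_0+c_1u+(c_2+c_3u)/\phi_0$. Multiply (4.3) by $u^n$ and put $u=0$. The coefficient of $v^{n-1}$ in $\dot N(0,v)=n\phi_0(v)^{n-1}\dot\phi(v)$ must be $B$ times that of $v^{n+1}$. This reads
$$c_3\binom{n-2}{n/2-1}=c_3\binom{n-2}{n/2},$$
so $c_3=0$. ∎

For the second order, let $\mathcal K$ have the basis $1,\nu,\kappa,s$, with
$$\nu\kappa=\alpha s,\qquad \nu^2=\beta s\qquad(\alpha,\beta\in\mathbb C),$$
and with all other products of $\nu,\kappa,s$ equal to zero. We write $P=P^0+\nu P^\nu+\kappa P^\kappa+sP^s$. Below, $\psi$ is an arbitrary series in $u\,\mathbb C[[1/u]]$.

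**Lemma 4.2.** *(a) In case (X), if $\beta=0$ and $\phi=\phi_0+\kappa u+\nu/(2\phi_0)+s\psi$, then $\alpha=0$.*

*(b) In case (N), if $\phi=\phi_0+\kappa+\nu/(u+A)+s\psi$, then $\alpha=\beta=0$.*

*Proof.* Modulo $\nu$ and $s$, the function $\phi$ is a quadratic polynomial. So $P^0$ and $P^\kappa$ can be read from (4.1).

(a) Since $P_1^0=0$, the $s$-component of $P_{-1}=\phi P_1$ shows that $\alpha P_1^\kappa/\phi_0$ is regular at a root $a$ of $\phi_0$. By (4.1), $P_1^\kappa(a)=\mathcal T''(0)/a^2\ne0$. Hence $\alpha=0$.

(b) Put $a=-A$, $\chi=1/(u-a)$ and $c=\mathcal T''(-1)\neq0$. Differentiating Chebyshev's equation $(4-K^2)\mathcal T''-K\mathcal T'+n^2\mathcal T=0$ at $K=-1$ gives $\mathcal T'''(-1)=-c$. By (4.1),
$$P_1^0(a)=0,\qquad (P_1^0)'(a)=\frac c{2a^2},\qquad P_1^\kappa(a)=-\frac c{2a^3},\qquad P_2^0(a)\ne0 .$$
The $s$-components of (2.6) for $j=1,2$ show that $\psi$ is rational and that both
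$$P_1^0\psi+(\alpha P_1^\kappa+\beta P_1^\nu)\chi\qquad\text{and}\qquad 2\phi_0\psi+2\alpha\chi+\beta\chi^2$$
are regular at $a$.

By the first expression, $\psi$ has at most a double pole at $a$. The second then gives $\beta=0$. If $\gamma$ is the coefficient of $\chi^2$ in $\psi$, the first gives $\gamma=\alpha/a$ and the second gives $\gamma=-\alpha/a$. Hence $\alpha=0$. ∎

*Proof of Proposition 3.4.* Let $\mathbf D$ be the differential of $\mathbf R$ at $b^*$, restricted to normalized $w$. If $\mathbf Dw=0$, Lemma 4.1 shows that $w$ is tangent to the model. The normalization then gives $w=0$. So $\mathbf D$ is injective, which settles case (R).

In case (N), $\mathbf R$ is holomorphic and adapted. Hence
$$\mathbf R(G(z)+w)=\mathbf Dw+\nu\kappa\,\Gamma_1+\nu^2\Gamma_2+o\big(|w|+|\nu\kappa|+|\nu|^2\big)$$
for constant vectors $\Gamma_1,\Gamma_2$. In case (X), take $(\nu,\kappa)=(E,A)$. The same expansion holds without the terms in $\nu^2$, because $\mathbf R(G(z))$ vanishes both for $A=0$ and for $E=0$.

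Suppose that $\mathbf Dw+\alpha\Gamma_1+\beta\Gamma_2=0$, with $\beta=0$ in case (X). Evaluate $G$ at the nilpotent displacement $(\nu,\kappa)$ from $z^*$, and add $sw$. This gives a zero of $\mathbf R$ over the algebra of Lemma 4.2. By the uniqueness in Lemma 2.1, its extension agrees with $G$ modulo $s$. It therefore has the form considered in Lemma 4.2.

Thus $\alpha=\beta=0$, and then $w=0$. The leading part of the expansion is an injective linear function of $(w,\nu\kappa,\nu^2)$ in case (N), and of $(w,\nu\kappa)$ in case (X). This proves the inequality. ∎

The local picture is now complete. Type (R) points are smooth. At a point of type (X), the families of orders $\ell$ and $2\ell$ cross. At a point of type (N), there is an extra tangent direction that belongs to no integrable family.

## 5. Application to the Frenkel–Kontorova chain and examples

Let $\beta_V(\rho)$ be the minimal energy per particle of the chain (1.1) at mean spacing $2\pi\rho$. Mather [Ma] proved that $\beta_V$ is differentiable at a rational $\rho$ if and only if $\rho$ carries an invariant circle of periodic orbits. A corner of $\beta_V$ is a plateau on which the spacing is locked as the chemical potential varies. Theorem 1.1 thus has the following consequence.

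**Corollary 5.1.** *If $\|V\|_{C^m}<\varepsilon$ and $V$ is not a Suris potential, then the chain has a plateau at some rational spacing in $J$.*

**Example 1.** The construction in Lemma 3.3(a) shows that small Suris potentials of order $\ell$ are $J$-integrable whenever $\overline J$ avoids $\frac1{2\ell}\mathbb Z$. For $J=(1/20,1/10)$, all the orders $\ell=1,2,3,4$ occur. The higher orders therefore cannot be omitted from Theorem 1.1.

**Example 2.** Let $g'=-2\arg(1+Ae^{ix})$ with small $A\ne0$, and let $\overline J$ avoid $\frac16\mathbb Z$. By (3.3), the perturbation
$$\dot V=\mathrm{Re}\,\frac{Ae^{ix}}{1+Ae^{ix}}$$
has constant average along every circle of periodic orbits with rotation number in $J$. It therefore satisfies all the first-order conditions for integrability.

The only Suris family through $g$ has order one, and $\dot V$ is not tangent to it. By Theorem 1.1, $\dot V$ is not the derivative of any $C^m$-differentiable path of $J$-integrable potentials through $g$. On such intervals, rigidity holds although infinitesimal rigidity fails.

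## Appendix A. Proof of Lemma 2.2

We first show that $\mathfrak j$ is defined over one cyclotomic field. Take $M\ge1/|J|$ as in Lemma 2.1, and suppose that $\mathbf R$ has coefficients in $\mathbb Q(e^{2\pi i/n_0})$. Choose $p_0\ge n_0$ so that
$$p|J|-1>\sqrt p\,\log p\qquad\text{for all }p>p_0 .$$
Put $n_1=n_0(p_0!)^M$ and $\mathbb F=\mathbb Q(e^{2\pi i/n_1})$. The ideal $\mathfrak j_{<M+1}$ is defined over $\mathbb F$. Let $k>M$, and assume inductively that $\mathfrak j_{<k}$ is defined over $\mathbb F$.

Suppose first that all prime factors of $k$ are at most $p_0$. Then $\gcd(k,n_1)>M$, so $e^{2\pi iJ}$ contains a root of unity $\lambda\in\mathbb F$ with $\lambda^k=1$. By Lemma 2.1(b), $\mathfrak j_{<k+1}$ is defined over $\mathbb F$.

Otherwise, some prime $p>p_0$ divides $k$. The polynomials $R_{\lambda,k}$ with $\lambda=e^{2\pi ir/p}$ and $r/p\in J$ all define the same class modulo $\mathfrak j_{<k}$. The stabilizer of this class in
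$$\mathrm{Gal}\big(\mathbb F(e^{2\pi i/p})/\mathbb F\big)=(\mathbb Z/p)^\times$$
contains every ratio of two such integers $r$.

If the stabilizer were a proper subgroup, some nonprincipal character modulo $p$ would be constant on at least $p|J|-1$ consecutive integers. This contradicts the Pólya–Vinogradov inequality, which bounds every such character sum by $\sqrt p\log p$ [Da, Ch. 23]. So the class is defined over $\mathbb F$, and the induction is complete.

Now let $\lambda=e^{2\pi ir_0/q}$ have order $q$, and put $d=\gcd(q,n_1)$. Its conjugates over $\mathbb F$ are the numbers $e^{2\pi ir/q}$ with $\gcd(r,q)=1$ and $r\equiv r_0\pmod d$. By inclusion–exclusion, the number of such $r$ with $r/q\in J$ is at least
$$|J|\,\varphi(q)/n_1-2^{\omega(q)},$$
where $\varphi$ is Euler's function and $\omega(q)$ counts the prime divisors of $q$. This is positive for all large $q$. Hence $\lambda$ has a conjugate in $e^{2\pi iJ}$. Since $\mathfrak j$ is defined over $\mathbb F$, every $R_{\lambda,k}$ belongs to $\mathfrak j$. ∎
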